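\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cA}{\mathcal{A}}
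\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sh}{\mathsf{s}}
\newcommand{\cl}{\mathsf{c}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Characteristic-free roots and Ulrich bundles on flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in characteristic zero every flag variety $G/P$ has an Ulrich bundle for every polarization. We also obtain Ulrich sheaves on Schubert varieties, and on integral complete intersections in products of Schubert and toric varieties. Our method uses the dilation of a monoid in place of Frobenius, on varieties that the dilation does not preserve.
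\end{abstract}

\maketitle
\setcounter{secnumdepth}{1}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Pushing forward by Frobenius divides degrees, and this turns many asymptotic statements in prime characteristic into exact ones. De Stefani, Monta\~no, and N\'u\~nez-Betancourt \cite{DMN} use the extension of semigroup rings $\kk[M]\subseteq\kk[\frac1mM]$ for the same purpose in any characteristic. For instance, they bound $a$-invariants by comparing the local cohomology of the two rings as $m$ grows. In this paper we carry their idea to varieties that are not toric, and we apply it to the existence of Ulrich sheaves.

A nonzero coherent sheaf $\cE$ on an $n$-dimensional variety $X\subseteq\PP^N$ is {\it Ulrich} if the twists $\cE(-1),\ldots,\cE(-n)$ have no cohomology. Eisenbud and Schreyer asked whether such a sheaf always exists \cite{ES}. Anghel recently found smooth complex surfaces for which it does not \cite{An}, and Lopez gave examples in all higher dimensions \cite{Lo}. In the positive direction, a smooth complex surface has Ulrich bundles for all large multiples of a polarization \cite{CH}. Pine proved that in prime characteristic smooth surfaces have Ulrich bundles, and smooth varieties have weakly Ulrich bundles, for every polarization \cite{Pi}.

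For flag varieties the question has been approached through irreducible equivariant bundles. These give Ulrich bundles on Grassmannians \cite{CM}. However, they give none on flag varieties of type $A$ with three or more steps in their minimal embedding \cite{CCHMW}, and none on most isotropic and exceptional Grassmannians \cite{Fo,LP}. As far as we know, existence has remained open for general $G/P$. Our main result settles it.

\begin{theoremx}[{Theorem \ref{ThmFlag}}]\label{MainFlag}
Let $G$ be a split semisimple group over a field of characteristic zero, $P$ a parabolic subgroup, and $\cL$ an ample line bundle on $G/P$. With respect to $\cL$, the variety $G/P$ has an Ulrich bundle, and each of its Schubert varieties has an Ulrich sheaf.
\end{theoremx}

It follows that the Chow form of each of these varieties has a power which is the determinant of a matrix of linear forms (see Corollary \ref{CorChow}). Our bundles need not be equivariant, and we do not bound their ranks.

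Complete intersections in projective space have Ulrich sheaves by a theorem of Herzog, Ulrich, and Backelin \cite{HUB}. We extend this to other ambient spaces, with equations whose classes need not be proportional to the polarization.

\begin{theoremx}[{Theorem \ref{ThmCI}}]\label{MainCI}
Over a field of characteristic zero, let $Z\subseteq G/P$ be a Schubert variety and $T$ a normal projective toric variety. Let $X\subseteq Z\times T$ be a geometrically integral subscheme of codimension $c$, cut out by $c$ sections of line bundles on $G/P\times T$. Then $X$ has an Ulrich sheaf with respect to every very ample line bundle on $G/P\times T$.
\end{theoremx}

The extension $\kk[M]\subseteq\kk[\frac1mM]$ for a free monoid defines the map $F_m:\PP^N\to\PP^N$ that raises each coordinate to the $m$-th power. This map does not preserve a typical flag variety. Indeed, if $G$ is simple and $G/P$ is not a projective space, then in characteristic zero $G/P$ has no finite endomorphism of degree greater than one \cite{PS}. We therefore introduce {\it root sheaves} (see Definition \ref{DefRoot}). A root sheaf of $X$ of order $m$ is a sheaf on $F_m^{-1}(X)$ whose reduction modulo $p$ is an iterated extension of copies of $\cO_X$. It takes the role of $\kk[\frac1mM]$.

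\begin{theoremx}[{Theorems \ref{ThmRoot} and \ref{ThmCriterion}}]\label{MainRoot}\
\begin{enumerate}
\item For all but finitely many primes $p$, a Schubert variety over $\ZZ_p$ has, in suitable coordinates, a root sheaf of order $m$ for every power $m>1$ of $p$.
\item Let $X\subseteq\PP^N_{\ZZ_p}$ have a geometrically integral Cohen--Macaulay special fiber. If $X$ has root sheaves of arbitrarily large order, then $X_{\QQ_p}$ has an Ulrich sheaf.
\end{enumerate}
\end{theoremx}

Part (1) relies on Lusztig's quantum Frobenius map \cite{Lu1}, which Kumar and Littelmann used to lift Frobenius splittings of flag varieties to characteristic zero \cite{KL}. The quantum coordinate ring contains $m$-th roots of some coordinates, but it is not commutative. The main step is to produce commuting roots of a full set of coordinates in a matrix ring over it (see Proposition \ref{PropCommute}). This step was suggested by the coordinates of Fock and Goncharov on configurations of flags \cite{FG}, and it uses the same matrices as the generalized Clifford algebras of Backelin and Herzog \cite{BH}.

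For part (2) we use direct images of line bundles on $(\PP^1)^n$, as in the constructions of supernatural bundles \cite{ES2} and lim Ulrich sequences \cite{IMW}. We cancel their unwanted cohomology with a single matrix of forms, found by means of a lattice point estimate (see Theorem \ref{ThmDensity}). A single matrix can always be lifted to characteristic zero, and the root sheaf lifts the module on which it acts.

The following conventions hold in the whole paper.

\begin{notation}\label{NotMain}
Let $p$ be a prime. We write $\oo$ for the ring of integers of a finite extension of $\QQ_p$, which we enlarge when needed, and $\varpi$ for a uniformizer. Toric varieties are normal, projective, and split, so they are defined over $\ZZ$. The varieties on which we seek Ulrich sheaves have positive dimension, the case of a point being trivial. If $\Gamma$ is a space of linear maps and $W$ is a subspace of their source, then $\Gamma W$ denotes the sum of the images of $W$.
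\end{notation}

\section{Background}

This section collects the known results that we use.

\subsection{Ulrich sheaves}
We refer to \cite{Be,ES} for the basic theory. Let $X\subseteq\PP^N$ be a closed subscheme of dimension $n$ over an infinite field, and let $\pi:X\to\PP^n$ be a finite linear projection. A nonzero coherent sheaf $\cE$ is Ulrich if and only if $\pi_*\cE$ is a trivial bundle \cite[Proposition 2.1]{ES}. In particular, $\cE$ is locally free when $X$ is a smooth variety. The next two lemmas are standard.

\begin{lemma}\label{LemKernel}
Let $\varphi:\cF\to\cG$ be a map of coherent sheaves on $X$ such that $H^i(\varphi(-t))$ is bijective for all $i$ and all $1\le t\le n$. If $\ker\varphi\ne0$, then $\ker\varphi$ is Ulrich.
\end{lemma}
\begin{proof}
Let $\cC$ be the complex $\pi_*\cF\to\pi_*\cG$. The cone of the evaluation map $R\Gamma(\cC)\otimes\cO\to\cC$ has no cohomology in the twists $0,-1,\ldots,-n$. Since $\cO,\ldots,\cO(n)$ generate the derived category of $\PP^n$ \cite{Bei}, this cone is zero. Hence the cohomology sheaves of $\cC$, among them $\pi_*\ker\varphi$, are trivial bundles.
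\end{proof}

\begin{lemma}\label{LemField}
Let $K\subseteq K'$ be infinite fields and let $X$ be defined over $K$. Then $X$ has an Ulrich sheaf if and only if $X_{K'}$ does.
\end{lemma}
\begin{proof}
Base change gives one implication. An Ulrich sheaf on $X_{K'}$ extends to a flat family over a finitely generated $K$-subalgebra of $K'$. By semicontinuity its fiber at a general closed point is Ulrich. This fiber is defined over a finite extension of $K$, and we push it forward to $X$.
\end{proof}

\subsection{Dilations of toric varieties}
Let $T$ be a toric variety. On its affine charts, the inclusions $\ZZ[M]\subseteq\ZZ[\frac1mM]\cong\ZZ[M]$ glue to a finite map $F_m:T\to T$. Every line bundle $\cL$ on $T$ satisfies $F_m^*\cL\cong\cL^m$, and $H^0(T,\cL)$ has a basis of monomials $s$, for which $F_m^*s=s^m$. If $\cL$ is very ample over one field, then these monomials define a closed embedding $T\subseteq\PP^N$ over $\ZZ$ that commutes with $F_m$.

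\subsection{Spaces of matrices}
We need a linear analogue of Hall's marriage theorem. Its hypothesis is King's semistability condition for the Kronecker quiver \cite{Ki}. The conclusion then follows from the description of semi-invariants as determinants \cite{DW}; see also \cite[Section 1]{DM}.

\begin{theorem}\label{ThmHall}
Let $V$ and $V'$ be vector spaces of the same finite dimension over an algebraically closed field $\kk$ of any characteristic. Let $\Gamma\subseteq\Hom(V,V')$ be a subspace with $\dim\Gamma W\ge\dim W$ for every subspace $W\subseteq V$. Then $\Gamma\otimes\Mat_r(\kk)$ contains an isomorphism $V^r\to (V')^r$ for some $r\ge1$, and hence for every multiple of $r$.
\end{theorem}

\subsection{Flag varieties and quantum groups}
We may take $G$ to be simply connected and defined over $\ZZ$, with simple roots $\alpha_i$. Let $\omega_1,\ldots,\omega_k$ be the fundamental weights that generate the Picard group of $G/P$. The letter $\lambda$ denotes an element of $\sum_j\ZZ_{\ge0}\omega_j$. Let $\bar V(\lambda)$ be the Weyl module over $\ZZ$, with highest weight vector $\bar v_\lambda$ and divided power operators $\bar E_i^{(r)},\bar F_i^{(r)}$. The maps $\bar v_{\lambda+\lambda'}\mapsto\bar v_\lambda\otimes\bar v_{\lambda'}$ make
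\[
R=\bigoplus_\lambda\bar V(\lambda)^*
\]
a commutative ring. Fix an element $w$ of the Weyl group, with Schubert variety $Z\subseteq G/P$. The Demazure module $\bar D(\lambda)\subseteq\bar V(\lambda)$ is generated under the $\bar E_i^{(r)}$ by the weight space of $w\lambda$. The following hold over every field \cite[Chapter 3]{BK}, \cite[II.14]{Ja}.

\begin{enumerate}
\item[(F1)] After base change, $R$ is the sum of the spaces of sections of all line bundles on $G/P$. It is generated in the degrees $\omega_1,\ldots,\omega_k$. The line bundle of degree $\lambda$ is ample if and only if all coefficients of $\lambda$ are positive.
\item[(F2)] The variety $Z$ is geometrically integral and Cohen--Macaulay. Its ideal in degree $\lambda$ is the annihilator of the Demazure module, and the dimension of that module does not depend on the field.
\end{enumerate}
Thus the ideal $I=\bigoplus_\lambda\bar D(\lambda)^\perp$ defines a model of $Z$ over $\ZZ$ whose fibers are the Schubert varieties.

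Lusztig's quantum group over $\ZZ[v^{\pm1}]$ has generators $E_i^{(r)},F_i^{(r)},K_i^{\pm1}$ \cite{Lu1,Lu2}. Let $d_i\in\{1,2,3\}$ symmetrize the Cartan matrix, and set $v_i=v^{d_i}$ and $(\alpha_i,\mu)=d_i\langle\mu,\alpha_i^\vee\rangle$. Then $K_i$ acts in weight $\mu$ by $v^{(\alpha_i,\mu)}$, and
\begin{equation}\label{EqCoprod}
\begin{aligned}
\Delta E_i^{(n)}&=\sum_{r+s=n}v_i^{rs}\,E_i^{(r)}K_i^s\otimes E_i^{(s)},\\
\Delta F_i^{(n)}&=\sum_{r+s=n}v_i^{-rs}\,F_i^{(r)}\otimes K_i^{-r}F_i^{(s)}.
\end{aligned}
\end{equation}
We use three facts.

\begin{enumerate}
\item[(Q1)] The quantum Weyl module $V(\lambda)$ is a finite sum of free weight spaces, and it is generated under the $F_i^{(r)}$ by a highest weight vector $v_\lambda$. There are module maps $V(\lambda+\lambda')\to V(\lambda)\otimes V(\lambda')$ with $v_{\lambda+\lambda'}\mapsto v_\lambda\otimes v_{\lambda'}$. Setting $v=1$ recovers the classical modules, operators, and maps \cite{APW,Lu2}.
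\item[(Q2)] Over $\QQ(v)$, the subspace of $V(\lambda)$ generated under the $E_i^{(r)}$ by the weight space of $w\lambda$ has dimension equal to the rank of $\bar D(\lambda)$ \cite{Ka}.
\item[(Q3)] Let $m$ be prime to $6$, and specialize $v$ to a primitive $m$-th root of unity $\zeta$. There is a $\ZZ[\zeta]$-linear map $V(m\lambda)\to\bar V(\lambda)\otimes\ZZ[\zeta]$ with $v_{m\lambda}\mapsto\bar v_\lambda$ that carries the action of $E_i^{(r)},F_i^{(r)},K_i$ to that of $\bar E_i^{(r/m)},\bar F_i^{(r/m)},1$. Here a divided power with non-integral exponent is zero.
\end{enumerate}
Fact (Q3) is the quantum Frobenius map \cite[Theorem 8.10]{Lu1} combined with the universal property of Weyl modules \cite{APW}; see also \cite{KL}.

\section{Root sheaves of toric and Schubert varieties}\label{SecRoots}

\begin{definition}\label{DefRoot}
Let $T$ be a toric variety, $X\subseteq T_{\ZZ_p}$ a closed subscheme, and $m>1$ a power of $p$. A {\it root sheaf} of $X$ of {\it order} $m$ is a nonzero coherent sheaf $\cM$ on $T_\oo$, for some $\oo$, such that:
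\begin{enumerate}
\item $\cM$ is flat over $\oo$;
\item $\cM/\varpi\cM$ has a finite filtration with all quotients isomorphic to $\cO_X\otimes\oo/\varpi$;
\item $\cM$ is annihilated by the ideal of $F_m^{-1}(X)$.
\end{enumerate}
\end{definition}

\begin{example}
If $F_m(X)\subseteq X$ and $X$ is flat over $\ZZ_p$, then $\cO_X$ is a root sheaf. For $X=T$, its direct image under $F_m$ is given on affine charts by the modules $\oo[\frac1mM]$ considered in \cite{DMN}.
\end{example}

\begin{remark}\label{RemRoot}
A root sheaf remains one after enlarging $\oo$, and after pushing forward along a monomial embedding $T\subseteq\PP^N$. If $T'$ is another toric variety, then $\cM\boxtimes\cO_{T'}$ is a root sheaf of $X\times T'$.
\end{remark}

Our constructions use two matrices.

\begin{notation}
Let $\zeta\in\oo$ be a primitive $m$-th root of unity. As $m$ is a power of $p$, we have $\zeta\equiv1$ modulo $\varpi$. On $\oo[z]/(z^m-1)$, let $\sh$ be multiplication by $z$ and let $\cl$ be the substitution $z\mapsto\zeta z$. We write them as matrices in the basis $(z-1)^{m-1},\ldots,z-1,1$. Then
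\[
\sh^m=\cl^m=1,\qquad \cl\sh=\zeta\sh\cl.
\]
We say that a square matrix {\it lies over} $x$ if, modulo $\varpi$, it is upper triangular with all diagonal entries equal to $x$. Both $\sh$ and $\cl$ lie over $1$.
\end{notation}

We first pass root sheaves to complete intersections, with the matrices of \cite{BH}.

\begin{proposition}\label{PropCI}
Suppose that $Y\subseteq T_{\ZZ_p}$ has a root sheaf of order $m$. Let $X\subseteq Y$ be the zero scheme of sections $h_1,\ldots,h_c$ of line bundles on $T_{\ZZ_p}$. Assume that $X\neq\emptyset$, and that these sections form a regular sequence on $Y_{\FF_p}$ at every point of $X_{\FF_p}$. Then $X$ has a root sheaf of order $m$.
\end{proposition}
\begin{proof}
Write $h_i=\sum_{a=1}^lb_as_a$ with $b_a\in\ZZ_p$ and monomials $s_a$. The matrices $\gamma_a=\cl^{\otimes(a-1)}\otimes\sh\otimes1^{\otimes(l-a)}$ lie over $1$, and they satisfy $\gamma_a^m=1$ and $\gamma_{a'}\gamma_a=\zeta\gamma_a\gamma_{a'}$ for $a<a'$. Set $\Theta_i=\sum_ab_a^{1/m}s_a\gamma_a$. The Gaussian binomial coefficients $\binom mr_\zeta$ vanish for $0<r<m$, so
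\[
\Theta_i^m=\sum_ab_as_a^m\cdot\Id=F_m^*h_i\cdot\Id.
\]
Also, $\Theta_i$ lies over $h_i$, because the residue of $b_a$ is in $\FF_p$. By letting the $\Theta_i$ act on different tensor factors, we make them commuting matrices of one size $r$.

Let $\cM$ be a root sheaf of $Y$, and let $\cC$ be the Koszul complex of $\Theta_1,\ldots,\Theta_c$ on $\cM^r$. We filter $\cC/\varpi\cC$ first by coordinates and then by the filtration of $\cM/\varpi\cM$. Each quotient is the Koszul complex of $h_1,\ldots,h_c$ on $\cO_Y\otimes\oo/\varpi$, which resolves $\cO_X\otimes\oo/\varpi$. Hence $H_0(\cC)$ satisfies (2), and $H_1(\cC/\varpi\cC)=0$. This vanishing shows that $\varpi$ is a nonzerodivisor on $H_0(\cC)$, which is (1). Finally, $F_m^*h_i=\Theta_i^m$ annihilates $H_0(\cC)$, which gives (3).
\end{proof}

We turn to Schubert varieties.

\begin{notation}
For the rest of this section $p>3$, and $V(\lambda)$ denotes the Weyl module over $\oo$ with $v=\zeta$. By (Q1),
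\[
A=\bigoplus_\lambda V(\lambda)^*
\]
is an associative graded $\oo$-algebra with $A/\varpi A=R\otimes\oo/\varpi$. We write $\bar a$ for the residue of $a\in A$. A functional {\it has weight} $\mu$ if it vanishes on all other weight spaces. Weights add under multiplication. We write $\chi_j$ for the functional of degree and weight $\omega_j$ with value $1$ on the highest weight vector, both in $A$ and in $R$. Let $\Fr:R\otimes\oo\to A$ be the sum of the duals of the maps in (Q3). It multiplies degrees and weights by $m$.
\end{notation}

\begin{lemma}\label{LemA}\
\begin{enumerate}
\item $\Fr$ is a ring homomorphism, and $\Fr(\chi_j)=\chi_j^m$.
\item If $a\in A_\lambda$ has weight $\lambda-\nu$, then $\chi_ja=\zeta^{(\nu,\omega_j)}a\chi_j$.
\item There is a graded two-sided ideal $J\subseteq A$ containing $\Fr(I)$ such that $A/J$ is free over $\oo$ and reduces to $R/I\otimes\oo/\varpi$.
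\end{enumerate}
\end{lemma}
\begin{proof}
For (1), consider the two composite maps from $V(m\lambda+m\lambda')$ to $\bar V(\lambda)\otimes\bar V(\lambda')\otimes\oo$. They agree on the highest weight vector. By \eqref{EqCoprod}, both carry $F_i^{(r)}$ to $\bar F_i^{(r/m)}$, so they are equal. The elements $\Fr(\chi_j)$ and $\chi_j^m$ both have weight $m\omega_j$ and value $1$ on $v_{m\omega_j}$.

For (2), let $u$ be a monomial of weight $-\nu$ in the $F_i^{(r)}$. Since $\chi_j$ vanishes below the highest weight, only one term of $\Delta u$ contributes to each product. By \eqref{EqCoprod},
\[
(\chi_ja)(uv_{\lambda+\omega_j})=a(uv_\lambda),\qquad
(a\chi_j)(uv_{\lambda+\omega_j})=\zeta^{-(\nu,\omega_j)}a(uv_\lambda).
\]

For (3), let $D(\lambda)\subseteq V(\lambda)$ be generated under the $E_i^{(r)}$ by the weight space of $w\lambda$. Ranks do not increase under specialization, so by (Q2) its rank is at most that of $\bar D(\lambda)$. Its image modulo $\varpi$ is the classical Demazure module, which has exactly that dimension by (F2). Thus $D(\lambda)$ is a direct summand of $V(\lambda)$ that reduces to $\bar D(\lambda)\otimes\oo/\varpi$. Set $J=\bigoplus_\lambda D(\lambda)^\perp$.

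The weight space of $w(\lambda+\lambda')$ in $V(\lambda)\otimes V(\lambda')$ is the tensor product of those of $w\lambda$ and $w\lambda'$. By \eqref{EqCoprod}, $D(\lambda+\lambda')$ therefore maps into $D(\lambda)\otimes D(\lambda')$, and so $J$ is a two-sided ideal. The map in (Q3) sends $D(m\lambda)$ into $\bar D(\lambda)\otimes\oo$, and so $\Fr(I)\subseteq J$.
\end{proof}

Let $G^+\subseteq G(\ZZ)$ be the group generated by the elements $u_i=\sum_r\bar E_i^{(r)}$. It acts on $R$ by the ring automorphisms $x\mapsto x\circ g$. We lift its generators to $A$ by allowing matrix coefficients.

\begin{definition}
A {\it lift} of $g\in G^+$ is a degree preserving homomorphism of $\oo$-algebras $\tau:A\to\Mat_m(A)$ such that $\tau(a)$ lies over $\bar a\circ g$ for all $a\in A$, and $\tau(\Fr x)=\Fr(x\circ g)\Id$ for all $x\in R$.
\end{definition}

\begin{lemma}\label{LemLift}\
\begin{enumerate}
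\item Each of $u_i$ and $u_i^{-1}$ has a lift.
\item For each $j$, the identity has a lift whose image commutes with $\chi_j\cl^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We start with (1). Let $t=\pm1$ and $\zeta_i=\zeta^{d_i}$. The matrices $\theta(r,h)=t^r\zeta_i^{\binom r2}\sh^r\cl^{d_ih}$ satisfy
\[
\theta(r,h)\,\theta(s,h')=\zeta_i^{sh-rs}\,\theta(r+s,h+h').
\]
For $a$ of weight $\mu$, set $h=\langle\mu,\alpha_i^\vee\rangle$ and
\[
\tau(a)=\sum_{r\ge0}(a\circ E_i^{(r)})\,\theta(r,h).
\]
The functional $a\circ E_i^{(r)}$ has weight $\mu-r\alpha_i$. Hence \eqref{EqCoprod} gives
\[
(ab)\circ E_i^{(n)}=\sum_{r+s=n}\zeta_i^{sh-rs}\,(a\circ E_i^{(r)})(b\circ E_i^{(s)}),
\]
and it follows that $\tau(ab)=\tau(a)\tau(b)$. As $\theta(r,h)$ lies over $t^r$, the matrix $\tau(a)$ lies over $\bar a\circ u_i^t$. By (Q3) we have $(\Fr x)\circ E_i^{(r)}=\Fr(x\circ\bar E_i^{(r/m)})$. Since $m$ is odd, $\theta(mr,mh)=t^r\Id$. Therefore $\tau(\Fr x)=\Fr(x\circ u_i^t)\Id$.

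For (2), set $\tau(a)=a\,\sh^{(\nu,\omega_j)}$ when $a\in A_\lambda$ has weight $\lambda-\nu$. The exponent is additive, and it is divisible by $m$ on the image of $\Fr$. So $\tau$ is a lift of the identity. The commutation follows from Lemma \ref{LemA} (2) and the relation $\cl^{-1}\sh=\zeta^{-1}\sh\cl^{-1}$.
\end{proof}

The next proposition is the main step of the construction.

\begin{proposition}\label{PropCommute}
Let $x_1,\ldots,x_l\in R$ be elements of the form $\chi_j\circ g$ with $g\in G^+$. For some $r\geq 1$ there are commuting matrices $y_1,\ldots,y_l\in\Mat_r(A)$ such that, for each $h$, the entries of $y_h$ have the degree of $x_h$, the matrix $y_h$ lies over $x_h$, and $y_h^m=\Fr(x_h)\Id$.
\end{proposition}
\begin{proof}
Call a family of homogeneous elements of $R$ {\it good} if it admits such matrices. The empty family is good. Suppose that $(x_h)$ is good and that $\tau$ is a lift of $g$. Applying $\tau$ to all entries of the $y_h$ gives block matrices that show that $(x_h\circ g)$ is good. By Lemma \ref{LemLift} (1), good families are thus preserved by $G^+$.

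Now take $\tau$ as in Lemma \ref{LemLift} (2). The block diagonal matrix with blocks $\chi_j\cl^{-1}$ commutes with every $\tau(y_h)$. It lies over $\chi_j$, and its $m$-th power is $\Fr(\chi_j)\Id$. So we may add $\chi_j$ to a good family. To add $\chi_j\circ g$, we translate the family by $g^{-1}$, add $\chi_j$, and translate back by $g$.
\end{proof}

\begin{notation}\label{NotCoord}
The $\QQ$-span of the $G^+$-orbit of $\chi_j$ is stable under each $\bar E_i=\log u_i$. As $\bar V(\omega_j)\otimes\QQ$ is irreducible, this span is $R_{\omega_j}\otimes\QQ$. We fix a basis inside each orbit, independently of $p$ and $m$, and let $x_1,\ldots,x_l$ be the union of these bases. For all but finitely many $p$ they are also bases over $\ZZ_p$. By (F1) they are then the coordinates of an embedding of $G/P$ over $\ZZ_p$ in a product $T_0$ of $k$ projective spaces, which we regard as a toric variety.
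\end{notation}

\begin{theorem}\label{ThmRoot}
For all but finitely many $p$, the Schubert variety $Z\subseteq T_0$ over $\ZZ_p$ has a root sheaf of order $m$ for every power $m>1$ of $p$.
\end{theorem}
\begin{proof}
Take $J$ from Lemma \ref{LemA} and $y_1,\ldots,y_l$ from Proposition \ref{PropCommute}. Let the $h$-th coordinate of $T_0$ act on the column vectors $(A/J)^r$ by the matrix $y_h$. As the $y_h$ commute, this defines a graded module over the multihomogeneous coordinate ring of $T_0$. Its graded components are finite free $\oo$-modules.

Since $y_h$ lies over $x_h$, the reduction modulo $\varpi$ has a filtration with $r$ quotients equal to $R/I\otimes\oo/\varpi$. By (F1) and Nakayama's lemma in each degree, the module is finitely generated. If $f$ is a polynomial in the ideal of $Z$, then
\[
f(y_1^m,\ldots,y_l^m)=\Fr\big(f(x_1,\ldots,x_l)\big)\Id
\]
has entries in $J$, so it acts as zero. The associated sheaf is therefore a root sheaf.
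\end{proof}

\section{Asymptotic growth of subspaces in cohomology}\label{SecGrowth}

In this section $\kk$ is an algebraically closed field. We study how subspaces of cohomology groups on a product of lines grow under multiplication.

\begin{notation}\label{NotQ}
Let $Q=(\PP^1)^n$ have affine coordinates $z_1,\ldots,z_n$, and let $L\cong\PP^1$ be the line $z_1=\cdots=z_{n-1}=0$. For $c\in\ZZ^n_{\ge0}$, let $S_c=H^0(Q,\cO(c))$ be the space of polynomials of degree at most $c_j$ in each $z_j$. Fix $\xi,\eta\in\RR^n$ with
\[
\xi_j<\eta_j\ \text{ and }\ \xi_j\eta_j>0\ \text{ for all }j,\qquad \xi_n>0.
\]
Let $q$ be the number of negative entries of $\xi$. The {\it density} of a subspace $W$ of a space $V$ is $d(W)=\dim W/\dim V$.
\end{notation}

\begin{lemma}\label{LemCoh}
Let $\cA$ be a vector bundle of rank $e$ on $Q$, and let $a=m\xi+O(1)$ be a sequence in $\ZZ^n$. For $m\gg0$ we have $H^i(\cA(a))=0$ for $i\ne q$, and
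\[
\dim H^q(\cA(a))=e\,m^n|\xi_1\cdots\xi_n|+O(m^{n-1}).
\]
The same holds with $\eta$ in place of $\xi$.
\end{lemma}
\begin{proof}
For line bundles the vanishing is the K\"unneth formula. The first $n+1$ steps of a left resolution of $\cA$ by sums of line bundles then give the vanishing for $i>q$. Serre duality reduces the case $i<q$ to the same statement for $\cA^\vee$ and $-\xi$. Finally, $\chi(\cA(a))$ is a polynomial in $a$ with leading form $e\,a_1\cdots a_n$.
\end{proof}

We use a monomial description of the cohomology of line bundles. Let $I(s)$ be the set of integers in $[0,s]$ if $s\ge0$, and in $[s+1,-1]$ if $s\le-2$. Let $a\in\ZZ^n$ have the signs of $\xi$, with all $|a_j|\ge2$, and set $B(a)=\prod_{j<n}I(a_j)$. Then
\[
E(a):=H^q(Q,\cO(a))=\bigoplus_{u\in B(a)}z^u\,\kk[z_n]_{\le a_n}.
\]
If $a+c$ satisfies the same conditions, then $S_c$ maps $E(a)$ to $E(a+c)$ by multiplying and discarding the terms with exponent outside $B(a+c)$.

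\begin{definition}
Order $\ZZ^{n-1}$ lexicographically, and let $W\subseteq E(a)^e$. We let $W_u\subseteq\kk[z_n]^e$ be the space of coefficients of $z^u$ in those elements of $W$ that have no term of smaller exponent. We set $\ini(W)=\bigoplus_uz^uW_u$. We say that $W$ is {\it full} if $W=\ini(W)$ and each nonzero $W_u$ spans $\kk(z_n)^e$ over $\kk(z_n)$.
\end{definition}

\begin{remark}\label{RemIn}
The order is compatible with addition, and $0$ is the least element of $\ZZ^{n-1}_{\ge0}$. Hence:
\begin{enumerate}
\item $\dim\ini(W)=\dim W$ and $S_c\ini(W)\subseteq\ini(S_cW)$;
\item if $g$ is an $e\times e$ matrix over $S_c$ and $u\in B(a)\cap B(a+c)$, then $(g|_L)W_u\subseteq(gW)_u$.
\end{enumerate}
\end{remark}

Multiplication increases the density of a full subspace by a definite amount.

\begin{lemma}\label{LemExpand}
Let $a\le b$ be vectors as above, and set
\[
\delta=\min_j\frac{b_j-a_j}{\max\{|I(a_j)|,|I(b_j)|\}}.
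\]
Let $W\subseteq E(a)^e$ have density $d$. If $W$ is full, or if $e=1$, then
\[
d(S_{b-a}W)\ge d+\frac\delta n\,d(1-d).
\]
\end{lemma}
\begin{proof}
If $e=1$ then $\ini(W)$ is full. By Remark \ref{RemIn} (1) we may therefore assume that $W$ is full. The set
\[
\Sigma=\{(u,i)\mid1\le i\le\dim W_u\}\subseteq B(a)\times\{1,\ldots,e(a_n+1)\}
\]
has density $d$ in a product of $n$ intervals. Let $v_j$ be the average of $x(1-x)$ over the lines in direction $j$, where $x$ is the density of $\Sigma$ on the line. We have the Efron--Stein inequality \cite{EfS}
\begin{equation}\label{EqES}
d(1-d)\le v_1+\cdots+v_n.
\end{equation}
To see it, identify the intervals with cyclic groups. The left side is the sum of the squared absolute values of the Fourier coefficients of $\Sigma$ at the nontrivial characters. The number $v_j$ is the same sum over the characters that are nontrivial on the $j$-th factor.

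Fix $j$, set $c=b_j-a_j$, and multiply $W$ by $\kk[z_j]_{\le c}$. The result is again full. We claim that a line in direction $j$ of density $x$ acquires density at least $x+\delta x(1-x)$. We may assume that $x>0$.

Suppose that $j<n$, and let $F\subseteq I(a_j)$ be the trace of $\Sigma$ on the line. The new trace contains $F'=(F+[0,c])\cap I(b_j)$. If $a_j>0$, then $|F'|\ge|F|+c$, so the new density is at least $x+\delta(1-x)$. Let $a_j<0$, and assume that $F''=I(b_j)\setminus F'$ is not empty, as otherwise the new density is $1$. The set $F''-[0,c]$ lies in $I(a_j)\setminus F$ and has at least $|F''|+c$ elements. Since $|I(a_j)|=|I(b_j)|+c$, we get $|F'|\ge|F|$. So the new density is at least $(1+\delta)x$.

Suppose that $j=n$. Let $U\subseteq\kk[z_n]^e$ be a finite-dimensional subspace that generates a $\kk[z_n]$-module $U'$ of rank $e$. Then $(U+z_nU)/z_nU$ surjects onto $U'/z_nU'$, so $\dim(U+z_nU)\ge\dim U+e$. By iteration $\dim W_u$ grows by at least $ec$, and the new density is at least $x+\delta(1-x)$. This proves the claim.

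We obtain $S_{b-a}W$ by performing these $n$ multiplications in any order. None of them lowers the density. If we start with direction $j$, the first one raises it by at least $\delta v_j$. We choose $j$ with $v_j$ maximal and apply \eqref{EqES}.
\end{proof}

For a general bundle, this gain absorbs the error terms.

\begin{theorem}\label{ThmDensity}
Let $\cA$ be a vector bundle of rank $e\geq 1$ on $Q$, let $c\in\ZZ^n_{\ge0}$, and let $\Gamma\subseteq\Hom(\cA,\cA(c))$ be a subspace containing $S_c\cdot\Id$. Assume that $\Gamma v$ spans $\cA\otimes\kk(L)$ over $\kk(L)$ for every nonzero $v\in\cA\otimes\kk(L)$. Let $a=m\xi+O(1)$ and $b=m\eta+O(1)$ be sequences in $\ZZ^n$. Then, for $m\gg0$, every subspace $W\subseteq H^q(\cA(a))$ satisfies
\[
d(S_{b-a-c}\Gamma W)\ge d(W),
\]
where the first density is taken in $H^q(\cA(b))$.
\end{theorem}
\begin{proof}
Write $V(a)=H^q(\cA(a))$, $d=d(W)$, and $\rho=\dim V(b)/\dim V(a)$. Fix $\gamma>0$ with $n\gamma<(\eta_j-\xi_j)/\max\{|\xi_j|,|\eta_j|\}$ for all $j$. For $m\gg0$, Lemma \ref{LemExpand} applies with $\delta/n\ge\gamma$ to any pair that differs from $(a,b)$ by fixed vectors. Choose $s\in\ZZ^n$ such that $\cA(s)$ and $\cA^\vee(s)$ are globally generated. By Lemma \ref{LemCoh},
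\[
\dim E(b\pm s)/\dim E(a\pm s)=(1+O(1/m))\rho.
\]
All implied constants are independent of $W$. Note that $S_{b-a}W\subseteq S_{b-a-c}\Gamma W$. We distinguish three cases.

First, assume that $d\le\frac1{3e}$. We embed $\cA$ in $\cO(s)^r$ with locally free quotient. By Lemma \ref{LemCoh}, this gives inclusions $V(a)\subseteq E(a+s)^r$ and $V(b)\subseteq E(b+s)^r$. Filter both by coordinates. The graded pieces $W^1,\ldots,W^r\subseteq E(a+s)$ of $W$ have density at most $\frac12$ for $m\gg0$, and the $i$-th piece of $S_{b-a}W$ contains $S_{b-a}W^i$. Lemma \ref{LemExpand} gives
\[
\dim S_{b-a}W\ge(1+\gamma/2)(1+O(1/m))\rho\dim W\ge\rho\dim W.
\]

Next, assume that $d\ge1-\frac1{3e}$. A surjection $\cO(-s)^r\to\cA$ induces surjections onto $V(a)$ and $V(b)$, again by Lemma \ref{LemCoh}. The preimage of $W$ in $E(a-s)^r$ has the same codimension as $W$, so its graded pieces have density at least $\frac12$. Applying Lemma \ref{LemExpand} to them gives
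\[
\codim S_{b-a}W\le(1-\gamma/2)(1+O(1/m))\rho\codim W\le\rho\codim W.
\]

Finally, assume that $\frac1{3e}\le d\le1-\frac1{3e}$. Choose $\phi:\cA\to\cO(s)^e$ that is bijective at the generic point of $L$. Let $f\in S_h$ be its determinant and $\psi:\cO(s)^e\to\cA(h)$ its adjugate. Then $\phi\psi=f$, $\psi\phi=f$, and $f|_L\ne0$. By Remark \ref{RemIn} (2), multiplication by $f$ from $E(a+s-h)^e$ to $E(a+s)^e$ has rank at least $\dim V(a)-O(m^{n-1})$. It factors through $\phi:V(a)\to E(a+s)^e$, whose kernel thus has dimension $O(m^{n-1})$.

Set $W'=\phi W$ and $\Gamma'=\phi\Gamma\psi$. The latter is a space of matrices over $S_{c+h}$. Its restriction to $L$ contains a nonzero scalar matrix, and it sends each nonzero vector to a spanning set. Hence
\[
W''=\bigoplus_{u\in B(a+s)\cap B(a+s+c+h)}z^u\,(\Gamma'|_L)W'_u\ \subseteq\ E(a+s+c+h)^e
\]
is full, and $\dim W''\ge\dim W-O(m^{n-1})$. Moreover, $W''\subseteq\ini(\Gamma'W')$ by Remark \ref{RemIn} (2). Since $\Gamma'W'=\phi\Gamma fW$, Remark \ref{RemIn} (1) gives
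\[
\dim S_{b-a-c}\Gamma W\ge\dim S_{b-a-c-h}\Gamma'W'\ge\dim S_{b-a-c-h}W''.
\]
By Lemma \ref{LemExpand}, the density of $S_{b-a-c}\Gamma W$ is at least $d+\gamma d(1-d)-O(1/m)$. This exceeds $d$ for $m\gg0$, because $d(1-d)$ is bounded away from zero.
\end{proof}

\section{Applications to Ulrich sheaves}

We begin by defining the bundles from which our Ulrich sheaves are built.

\begin{notation}\label{NotU}
We work over a field or over $\oo$. Set $\one=(1,\ldots,1)$. The elementary symmetric polynomials in $z_1,\ldots,z_n$ of degrees $0,\ldots,n$ define a finite flat map $\sigma:Q\to\PP^n$ of degree $n!$ with $\sigma^*\cO(1)=\cO(\one)$. On $L$ it is the embedding $z_n\mapsto(1:z_n:0:\cdots:0)$.

Let $l_0,\ldots,l_n$ be part of a basis of the linear forms on $\PP^N$. They define a map $\pi:\Omega\to\PP^n$, where $\Omega$ is the complement of their common zeros. Let $\widetilde\Omega=\Omega\times_{\PP^n}Q$. For $a\in\ZZ^n$, the direct image $\cU(a)$ of $\cO_{\widetilde\Omega}(a)$ is a vector bundle of rank $n!$ on $\Omega$, and $\cU(a)\otimes\cO(t)=\cU(a+t\one)$.

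A {\it form} of degree $c$ is a section of $\cO_{\widetilde\Omega}(c)$. It defines maps $\cU(a)\to\cU(a+c)$. As $\widetilde\Omega$ is the total space of $\cO(\one)^{N-n}$ over $Q$, the forms of degree $c$ make up a direct sum of modules $H^0(Q,\cO(c-j\one))$. In particular, every form over $\oo/\varpi$ lifts to $\oo$.
\end{notation}

The next proposition provides the matrix that we lift.

\begin{proposition}\label{PropMatrix}
Let $X\subseteq\PP^N$ be integral and Cohen--Macaulay of dimension $n$ over an algebraically closed field $\kk$. One can choose $l_0,\ldots,l_n$ with $X\subseteq\Omega$ such that the following holds for $m\gg0$. There are vectors $a^0,\ldots,a^n\in\ZZ^n$, positive integers with $r_0>r_1+\cdots+r_n$, and a matrix of forms
\[
\varphi:\cU(a^0)^{r_0}\longrightarrow\bigoplus_{i=1}^n\cU(a^i)^{r_i}
\]
such that $\varphi\otimes\cO_X(-tm)$ is bijective on all cohomology groups for $1\le t\le n$.
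\end{proposition}
\begin{proof}
For general $l_0,\ldots,l_n$ we have $X\subseteq\Omega$, and by Bertini's theorem $l_2,\ldots,l_n$ cut out an integral curve $C\subseteq X$. Since $X$ is Cohen--Macaulay, $\cA=\sigma^*\pi_*\cO_X$ is a vector bundle on $Q$. We have
\[
H^i(\cU(a)\otimes\cO_X(t))=H^i(Q,\cA(a+t\one)),
\]
and $\cA\otimes\kk(L)$ is the field $\kk(C)$. For some $j$, the homogeneous polynomials of degree $j$ on $\PP^N$, divided by $l_0^j$, span $\kk(C)$ over $\kk(L)$. Hence the forms of degree $c=j\one$ define a space $\Gamma$ as in Theorem \ref{ThmDensity}.

We now choose the twists. For $0<\epsilon<\frac12$ and $1\le i\le n$, define $\xi^0,\xi^i\in\RR^n$ by
\[
\xi^0_j=j+\epsilon,\qquad
\xi^i_j=\begin{cases}j+2\epsilon&\text{if }j<i,\\ j+1-\epsilon&\text{if }j\ge i.\end{cases}
\]
For $1\le t\le n$, each pair $(\xi^0-t\one,\xi^i-t\one)$ is as in Notation \ref{NotQ}, with $q=t-1$. Set $f_t(\xi)=\prod_j|\xi_j-t|$. As $\epsilon\to0$, the matrix $(f_t(\xi^i))_{1\le t,i\le n}$ tends to a diagonal matrix with positive diagonal, and $f_t(\xi^0)/\epsilon$ tends to $(t-1)!(n-t)!$. We may thus fix $\epsilon$ so that the system
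\[
\sum_{i=1}^n\beta_if_t(\xi^i)=f_t(\xi^0),\qquad 1\le t\le n,
\]
has a unique solution, with all $\beta_i>0$ and $\sum_i\beta_i<1$.

Set $a^i=\lfloor m\xi^i\rfloor$ and $V^i_t=H^{t-1}(\cA(a^i-tm\one))$ for $0\le i\le n$. By Lemma \ref{LemCoh}, the other cohomology groups of these twists vanish for $m\gg0$, and $\dim V^i_t/m^n$ tends to $f_t(\xi^i)$ times the rank of $\cA$. So for $m\gg0$ the system with $\dim V^i_t$ in place of $f_t(\xi^i)$ also has a unique solution, which is rational, positive, and of sum less than one. Clearing denominators, we obtain positive integers with $r_0>r_1+\cdots+r_n$ and
\begin{equation}\label{EqBalance}
r_0\dim V^0_t=\sum_{i=1}^nr_i\dim V^i_t,\qquad1\le t\le n.
\end{equation}

Let $\Gamma_t$ be the space of maps $(V^0_t)^{r_0}\to\bigoplus_{i\geq 1}(V^i_t)^{r_i}$ induced by matrices of forms. Given a subspace $W$ of the source, let $W_0\subseteq V^0_t$ be the sum of its coordinate projections. Then $\Gamma_tW$ contains $\bigoplus_i(S_{a^i-a^0-c}\Gamma W_0)^{r_i}$. By Theorem \ref{ThmDensity} and \eqref{EqBalance},
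\[
\dim\Gamma_tW\ge d(W_0)\sum_{i=1}^nr_i\dim V^i_t=r_0\dim W_0\ge\dim W.
\]
We apply Theorem \ref{ThmHall}. After multiplying $r_0,\ldots,r_n$ by a common integer, each $\Gamma_t$ contains an isomorphism. The condition for each $t$ then defines a nonempty open subset of the vector space of matrices of forms. We take $\varphi$ in the intersection of these subsets.
\end{proof}

A root sheaf lets us move this matrix to characteristic zero and divide the twists by $m$.

\begin{theorem}\label{ThmCriterion}
Let $X\subseteq\PP^N_{\ZZ_p}$ be a closed subscheme whose special fiber is geometrically integral and Cohen--Macaulay of dimension $n$. If $X$ has root sheaves of arbitrarily large order, then $X_{\QQ_p}$ has an Ulrich sheaf.
\end{theorem}
\begin{proof}
Choose a root sheaf $\cM$ whose order $m$ is large enough for Proposition \ref{PropMatrix} to apply to $X_{\overline\FF_p}$. After enlarging $\oo$, the resulting $l_0,\ldots,l_n$ and $\varphi$ are defined over $\oo/\varpi$. We lift them to $\oo$. The support of $\cM$ is proper over $\oo$ and its special fiber lies in $\Omega$, so the whole support lies in $\Omega$. Therefore $\cC=\varphi\otimes\cM$ is a two-term complex of $\oo$-flat coherent sheaves on $\PP^N_\oo$.

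Fix $1\le t\le n$. The complex $\cC/\varpi\cC$ has a finite filtration with quotients $\varphi\otimes\cO_X\otimes\oo/\varpi$. By the choice of $\varphi$, its twist by $-tm$ has no hypercohomology. So $\varpi$ acts bijectively on the finitely generated $\oo$-modules $\mathbb H^i(\cC(-tm))$, and they vanish by Nakayama's lemma.

Let $K$ be the fraction field of $\oo$. By Definition \ref{DefRoot} (3), $F_{m*}\cC_K$ is a complex of coherent sheaves on $X_K$. Since $F_m$ is finite and $F_m^*\cO(1)=\cO(m)$, we have
\[
\mathbb H^i\big((F_{m*}\cC_K)(-t)\big)=\mathbb H^i(\cC_K(-tm))=0.
\]
By flatness $\cM_K$ has support of dimension $n$. Together with semicontinuity of fiber dimension, this gives $\dim X_K=n$. At a generic point of that support the source of $\cC_K$ has greater length than its target, because $r_0>r_1+\cdots+r_n$. Hence the map in $F_{m*}\cC_K$ has a nonzero kernel. This kernel is Ulrich by Lemma \ref{LemKernel}, and Lemma \ref{LemField} gives an Ulrich sheaf over $\QQ_p$.
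\end{proof}

We can now prove our main result.

\begin{theorem}\label{ThmFlag}
Let $G$ be a split semisimple group over a field of characteristic zero, $P$ a parabolic subgroup, and $\cL$ an ample line bundle on $G/P$. Every Schubert variety $Z\subseteq G/P$ has an Ulrich sheaf with respect to $\cL$. In particular, $G/P$ has an Ulrich bundle.
\end{theorem}
\begin{proof}
By (F1), $\cL$ is the restriction of a very ample line bundle on the variety $T_0$ of Notation \ref{NotCoord}. We embed $T_0$ in $\PP^N$ by its monomials and fix a large prime $p$. By Theorem \ref{ThmRoot} and Remark \ref{RemRoot}, the subscheme $Z\subseteq\PP^N_{\ZZ_p}$ has root sheaves of arbitrarily large order. By (F2) and Theorem \ref{ThmCriterion}, it has an Ulrich sheaf over $\QQ_p$. Lemma \ref{LemField} gives one over $\QQ$, and then over every field of characteristic zero. On the smooth variety $Z=G/P$ this sheaf is locally free.
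\end{proof}

The same argument covers complete intersections, once they are defined over $\ZZ_p$.

\begin{theorem}\label{ThmCI}
Over a field $K$ of characteristic zero, let $Z\subseteq G/P$ be a Schubert variety and $T$ a toric variety. Let $X\subseteq Z\times T$ be a geometrically integral subscheme of codimension $c$, cut out by sections $h_1,\ldots,h_c$ of line bundles on $G/P\times T$. Then $X$ has an Ulrich sheaf with respect to every very ample line bundle $\cL$ on $G/P\times T$.
\end{theorem}
\begin{proof}
By (F1), the $h_i$ extend to sections of line bundles on the toric variety $T_0\times T$, and $\cL$ extends to a very ample line bundle on it. Let $\Lambda\subseteq K$ be the ring generated by the coefficients of the $h_i$. After inverting an element of $\Lambda$, all fibers of $X_\Lambda$ are geometrically integral of codimension $c$ in $Z\times T$.

Cassels proved that a finitely generated field of characteristic zero embeds in $\QQ_p$ for infinitely many $p$, in such a way that finitely many given nonzero elements become units of $\ZZ_p$ \cite{Ca}. We thus have an embedding $\Lambda\subseteq\ZZ_p$ with $p$ as in Theorem \ref{ThmRoot}. The special fiber of $Z\times T$ is Cohen--Macaulay by (F2) and Hochster's theorem \cite{Ho}. So the $h_i$ form a regular sequence along $X_{\FF_p}$, and $X_{\FF_p}$ is Cohen--Macaulay.

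By Theorem \ref{ThmRoot}, Remark \ref{RemRoot}, and Proposition \ref{PropCI}, $X_{\ZZ_p}$ has root sheaves of arbitrarily large order in the monomial embedding given by $\cL$. Theorem \ref{ThmCriterion} gives an Ulrich sheaf over $\QQ_p$. By Lemma \ref{LemField} there is one over the fraction field of $\Lambda$, and hence over $K$.
\end{proof}

We record the usual consequences of the existence of an Ulrich sheaf.

\begin{corollary}\label{CorChow}
Let $X$ be an $n$-dimensional variety as in Theorem \ref{ThmFlag} or Theorem \ref{ThmCI}, embedded by $\cL$.
\begin{enumerate}
\item The homogeneous coordinate ring of $X$ has a nonzero graded maximal Cohen--Macaulay module with a linear resolution over the polynomial ring.
\item A power of the Chow form of $X$ is the determinant of a matrix of linear forms in the Pl\"ucker coordinates.
\item The cohomology tables of coherent sheaves on $X$ and on $\PP^n$ span the same cone.
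\end{enumerate}
\end{corollary}
\begin{proof}
Let $\cE$ be an Ulrich sheaf on $X$. Parts (1) and (2) follow from \cite[Proposition 2.1 and Theorem 0.3]{ES}. For (3), let $\pi:X\to\PP^n$ be a finite linear projection. The functor $\pi_*$ preserves cohomology tables, and $\cG\mapsto\cE\otimes\pi^*\cG$ multiplies them by the rank of the trivial bundle $\pi_*\cE$.
\end{proof}

Toric varieties and flag varieties are both spherical, which suggests the following question. Our construction does not answer it.

\begin{question}
Does every projective spherical variety in characteristic zero have an Ulrich sheaf for every very ample line bundle?
\end{question}

\end{document}
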